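\documentclass{article}

\title{Pinned Distance Sets and the Complexity of Bisectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{obs}[thm]{Observation}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\dimH}{dim_H}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ve}{\varepsilon}

\begin{document}
\maketitle

\begin{abstract}
Let $E\subseteq\R^2$ be an analytic set of Hausdorff dimension greater than one. We prove that the pinned distance set $\Delta_xE$ has Hausdorff dimension greater than $0.838$, and in particular greater than $5/6$, for every $x$ outside a set of dimension at most one. The best previous bound was $0.7813\ldots$. We also prove that $\Delta_xE$ has dimension one for every $x$ outside a set of dimension less than $1.63$. The proofs use Kolmogorov complexity.
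\end{abstract}

\section{Introduction}
For $E\subseteq\R^2$ and $x\in\R^2$, the \textit{distance set} and the \textit{pinned distance set} are
\[\Delta E=\{\|y-z\|\mid y,z\in E\},\qquad \Delta_xE=\{\|x-y\|\mid y\in E\}.\]
Erd\H{o}s asked how small $\Delta E$ can be when $E$ is finite, and Guth and Katz \cite{GK} gave a nearly sharp answer. Falconer \cite{Fal} conjectured that $\Delta E$ has positive measure when $E$ is compact and $\dimH(E)>1$. A proof of this conjecture was recently released by OpenAI \cite{OAI}; see also \cite{BIY,ILLLR}.

That theorem concerns the unpinned set. To our knowledge it is still open whether $\dimH(E)>1$ forces some $\Delta_xE$ with $x\in E$ to have dimension one. Guth, Iosevich, Ou and Wang \cite{GIOW} showed that some such set has positive measure when $\dimH(E)>5/4$.

Write $s=\dimH(E)$, and suppose that $1<s\le 3/2$. Several lower bounds for $\dimH(\Delta_xE)$ are known to hold outside a set of pins $x$ of dimension at most one. Keleti and Shmerkin \cite{KS} obtained $2s/3$, Liu \cite{Liu20} obtained $\min\{1,s-1/3\}$, and Shmerkin \cite{Shm} obtained $29/42$. Stull \cite{Stull} used effective dimension to reach $s/4+1/2$, and his method was developed further with Fiedler \cite{FS23}. The best bound for $s$ near one is due to Iosevich and Yavicoli \cite{IY}. It tends to $0.7813\ldots$ as $s$ decreases to one.

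Our bounds involve an exponent of Katz and Tardos \cite{KT}. Throughout,
\[\lambda=\frac{10-3\mathrm{e}}{24-7\mathrm{e}}=0.3711\ldots,\qquad \mu=1-\lambda,\]
where $\mathrm{e}$ is the base of the natural logarithm.

\begin{thm}\label{thm:main}
Let $1<s\le 3/2$, and let $E\subseteq\R^2$ be analytic with $\dimH(E)\ge s$. For all $x\in\R^2$ outside a set of Hausdorff dimension at most $1$,
\[\dimH(\Delta_xE)\ \ge\ 1-\frac{\mu}{2+3\mu}(3-2s)\ \ge\ \frac s3+\frac12 .\]
In particular, $\dimH(\Delta_xE)>\frac{38-11\mathrm{e}}{45-13\mathrm{e}}=0.8381\ldots$ for all such $x$.
\end{thm}

This exceeds each of the bounds above on the whole range $1<s\le5/4$. For example, at $s=1.18$ it gives $0.896\ldots$, where \cite{IY} gives $0.856\ldots$. Liu's bound remains stronger for $1.26\le s<3/2$.

Theorem \ref{thm:main} is the case $t=1$ of a result which allows larger exceptional sets. Put
\[t_0(s)=1+\mu\,\frac{3-2s}{2-s},\qquad k(s,t)=\frac{\mu(3-2s)-(t-1)(2-s)}{3+3\mu-t}.\]

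\begin{thm}\label{thm:general}
Let $1<s\le3/2$ and $1\le t\le t_0(s)$, and let $E\subseteq\R^2$ be analytic with $\dimH(E)\ge s$. For all $x\in\R^2$ outside a set of Hausdorff dimension at most $t$,
\[\dimH(\Delta_xE)\ge 1-k(s,t).\]
\end{thm}

Since $k(s,t_0(s))=0$, every analytic $E$ of dimension greater than one satisfies
\[\dimH\{x\in\R^2\mid\dimH(\Delta_xE)<1\}<2-\lambda<1.63 .\]
The corresponding bound from \cite{Liu20} is $5-3s$, which becomes trivial as $s$ decreases to one. Letting $t$ increase to $s$ in Theorem \ref{thm:general} gives a bound for pins in $E$, which improves Liu's $(4s-2)/3$ for $s\le1.2$. We do not settle the pinned conjecture, nor do we lower the threshold $5/4$.

We now outline the proof. By the point-to-set principle, it is enough to bound the complexity of $\|x-y\|$, given $x$, for suitably independent points $x$ and $y$. If this complexity is low, then there are many points $z,z'$ which resemble $y$ and lie almost on the same circle about $x$. The pin lies close to their perpendicular bisector, so the pair $z,z'$ reveals a projection of $x$. This is the mechanism of \cite{Stull}.

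The direction of the bisector is the mean of the angles of $z$ and $z'$ as seen from $x$. For finite sets, this was exploited by Solymosi and T\'oth \cite{ST}, building on Sz\'ekely \cite{Sze}, and then by Katz and Tardos \cite{KT}. Iosevich and Yavicoli \cite{IY} brought it to the present problem, where they combined the Katz--Tardos estimate with the Furstenberg set estimate of Ren and Wang \cite{RW}. We use the same two inputs. With Ramsey's theorem, the first gives a single bisector whose direction is complex at every precision (Lemma \ref{lem:direction}). The second turns this into a projection bound (Section \ref{sec:proj}).

The main new ingredient is Lemma \ref{lem:transfer}. Roughly, if $z$ and $z'$ agree to $m$ digits, then the digits of $\|x-y\|$ beyond position $m+n$ carry at least as much information as $z,z'$ reveal about the digits of $x$ beyond position $n$. We apply this both to the closest available pairs and to the most distant ones. The two applications constrain the complexity of $x$ on two adjacent ranges of precisions. In Section \ref{sec:eff} we show that these constraints are incompatible with a large loss. That regularity of the pin alone can prevent any loss was shown in \cite{FS24,Liu26}.

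\section{Preliminaries}

\subsection{Kolmogorov complexity and effective dimension}
Logarithms are to base $2$, and $\xi_+=\max\{\xi,0\}$. We write $K^A(p\mid q)$ for the prefix-free Kolmogorov complexity of a finite object $p$ given $q$, relative to an oracle $A\subseteq\N$; see \cite{LV}. For $z\in\R^n$, let $K^A_r(z)$ be the least complexity of a rational point within $2^{-r}$ of $z$. Up to $O(\log r)$, this is the complexity of the dyadic cube of side $2^{-r}$ containing $z$ \cite{LS20}. The \textit{effective dimension} of $z$ is
\[\dim^A(z)=\liminf_{r\to\infty}\frac{K_r^A(z)}{r}.\]
A point used as an oracle stands for its binary expansion.

\subsection{The point-to-set principle}
\begin{thm}[J. Lutz and N. Lutz \cite{LL}]\label{thm:p2s}
For every $E\subseteq\R^n$,
\[\dimH(E)=\min_{A\subseteq\N}\ \sup_{z\in E}\ \dim^A(z).\]
\end{thm}

\subsection{Classical results}
Let $\pi_x(y)=(y-x)/\|y-x\|$ denote the radial projection from $x$.

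\begin{thm}[Orponen \cite{Orp}]\label{thm:orponen}
Let $\nu$ be a compactly supported measure on $\R^2$ with finite $s$-energy for some $1<s<2$. The set of $x\notin\operatorname{spt}\nu$ for which $\pi_{x\#}\nu$ is not absolutely continuous on $\mathcal S^1$ has Hausdorff dimension at most $2-s$.
\end{thm}

\begin{thm}[Katz and Tardos {\cite[Corollary 5]{KT}}]\label{thm:KT}
For every $\lambda'<\lambda$ there are $m\in\N$ and $c>0$ with the following property. If $S_1,\dots,S_n\subseteq\R$ are pairwise disjoint sets of $m$ elements each, then
\[\Big|\bigcup_{i\le n}\{\xi+\xi'\mid \xi,\xi'\in S_i,\ \xi\ne\xi'\}\Big|\ge c\,n^{\lambda'}.\]
\end{thm}

\begin{remark}
Our proofs use only this property of $\lambda$, together with $1/3\le\lambda\le1/2$. With $1/3$ in place of $\lambda$ the property is elementary, since three numbers are determined by their pairwise sums. That choice already gives the bound $s/3+1/2$.
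\end{remark}

Let $\delta=2^{-n}$. A nonempty finite family $\mathcal P$ of dyadic $\delta$-squares is a $(\delta,\beta,C)$\textit{-set} if every ball of radius $\rho\in[\delta,1]$ meets at most $C\rho^\beta|\mathcal P|$ of them. A \textit{dyadic $\delta$-tube} is the union of the lines whose slope and intercept lie in a given dyadic $\delta$-square of $[-1,1]\times\R$. We identify each tube with this square.

\begin{thm}[Ren and Wang {\cite[Theorem 4.1]{RW}}]\label{thm:RW}
Let $\beta\in(0,2]$, $\gamma\in(0,1]$ and $\ve>0$. There is an $\eta>0$ such that the following holds for all small $\delta$. Let $\mathcal P$ be a $(\delta,\beta,\delta^{-\eta})$-set of squares in $[0,1)^2$, and let $\mathcal T$ be a family of dyadic $\delta$-tubes. Suppose that for each $p\in\mathcal P$, the family $\mathcal T$ contains a $(\delta,\gamma,\delta^{-\eta})$-set of $M$ tubes which all meet $p$. Then
\[|\mathcal T|\ge \delta^{-\min\{\beta,\,(\beta+\gamma)/2,\,1\}+\ve}\,M .\]
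\end{thm}

\subsection{Normalized complexity and two lemmas}\label{sec:norm}
Like \cite{IY}, we divide complexities by $r$ and pass to a limit, which removes all logarithmic errors. Fix an oracle $A$, which we omit from the notation, and a nonprincipal ultrafilter $\mathcal U$ on $\N$. Until the end of Section \ref{sec:dist}, limits in $r$ and $o(r)$ terms are taken along $\mathcal U$. The phrase ``for most $r$'' means for all $r$ in some member of $\mathcal U$.

A \textit{variable} is a sequence $X=(X(r))_{r\in\N}$ of finite objects encoded by strings of length $O(r)$. For variables $X,Y,Z$ let
\[H(X\mid Y)=\lim_r\frac{K(X(r)\mid Y(r))}{r},\qquad I(X:Y\mid Z)=H(X\mid Z)-H(X\mid Y,Z).\]
By the symmetry of information, the chain rule
\[H(X,Y\mid Z)=H(X\mid Z)+H(Y\mid X,Z)\]
holds exactly. Hence $I$ is symmetric and nonnegative, and $H$ and $I$ obey the usual rules for entropy and mutual information. We say that $Y$ \textit{determines} $X$ if $H(X\mid Y)=0$.

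Let $z=(z(r))$ be a bounded sequence in $\R^n$, possibly constant, and let $0\le a\le1$. We write $z_a$ for the variable obtained by rounding each coordinate of $z(r)$ down to a multiple of $2^{-\lfloor ar\rfloor}$. For $a\le b$, the variable $z_b$ determines $z_a$, and $H(z_b\mid z_a)\le n(b-a)$. Also $H(z_0)=0$. For a bounded sequence $\xi(r)\ge0$, let
\[\ord\xi=\lim_r\frac{-\log\xi(r)}{r}\in[0,\infty].\]
If $\ord\|z-z'\|\ge a$, then $z_a$ and $z'_a$ determine each other. Inside $H$ and $I$, the symbol $x$ always abbreviates $x_1$.

The first lemma produces a generic object with prescribed upper bounds on its complexity. This is the typization method of \cite{HRSV}. The surrogate points of \cite{CCLLMS} are a related device.

\begin{lem}\label{lem:select}
Let $X,Y,Z$ be variables. Suppose that $X(r)$ belongs to a set $P(r)$ of strings of length $O(r)$, and that $P(r)$ can be enumerated from $Y(r)$ by a program of length $o(r)$. Then there is a variable $X'$ with $X'(r)\in P(r)$ and $H(X'\mid Y,Z)\ge H(X\mid Y)$.
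\end{lem}
\begin{proof}
Describing $X(r)$ by its position in the enumeration gives $K(X(r)\mid Y(r))\le\log|P(r)|+o(r)$. By counting programs, some element of $P(r)$ has complexity at least $\log|P(r)|-1$ given $(Y(r),Z(r))$.
\end{proof}

The definition of $P(r)$ may include $O(\sqrt r)$ upper bounds on complexities. Each such condition is enumerable, and listing the bounds takes $O(\sqrt r\log r)$ bits. In particular, we may impose a bound at every precision which is a multiple of $\lceil\sqrt r\rceil$. In the limit, the bound then holds at every precision. We call this \textit{imposing the bound at all precisions}.

\begin{lem}\label{lem:sums}
Let $0<\lambda'<\lambda$, and let $m$ be as in Theorem \ref{thm:KT}. Let $X^1,\dots,X^m$ be integer variables which are distinct for most $r$. If $H(X^i+X^j\mid Y)\le h$ for all $i<j$, then $H(X^i\mid Y)\le h/\lambda'$ for some $i$.
\end{lem}
\begin{proof}
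Fix $\ve>0$, and let $S$ be the set of integers of complexity at most $(h+\ve)r$ given $Y(r)$. Enumerate the $m$-element sets of integers whose pairwise sums all lie in $S$. Accept a set if it is disjoint from those accepted earlier. By Theorem \ref{thm:KT}, only $O(2^{(h+\ve)r/\lambda'})$ sets are accepted.

For most $r$, the set $\{X^1(r),\dots,X^m(r)\}$ is enumerated, so it meets an accepted set. One of its elements therefore has complexity at most $(h+\ve)r/\lambda'+O(\log r)$ given $Y(r)$. Take the limit in $r$, and then let $\ve\to0$.
\end{proof}

\section{Projection results}\label{sec:proj}
In this section we bound the information about a point $x\in\R^2$ that is contained in a line passing close to it. Put
\[G(u)=H(x_u),\qquad g(u)=G(u)-u .\]
Then $g$ is $1$-Lipschitz and $g(0)=0$. Fix $0\le w\le1$. Let $\ell$ be a variable whose values are rational lines, and assume that $\ord\dist(x,\ell)\ge w$. Let $\omega\in[0,\pi)$ be the angle of $\ell$, and put
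\[\phi(i)=H(\omega_i\mid x),\qquad R(u,u')=(u'-u)-I(x_{u'}:\ell\mid x_u)\quad(0\le u\le u'\le w).\]
Thus $R$ measures the shortfall from one bit of information per digit. By the chain rule, $R$ is additive over adjacent intervals.

\begin{thm}\label{thm:proj}
Let $0\le v\le w$.
\begin{enumerate}
\item[\textup{(i)}] We have
\[R(v,w)\le\max_{v\le u\le w}\big\{g(v)-g(u)+(w-u)-\phi(w-u)\big\}.\]
\item[\textup{(ii)}] Let $a>0$ and $0<\ve<1$. Suppose that $g\ge g(v)$ on $[v,w]$, and that $\phi(i)\ge(1-\ve)\big(i-\mu(i-a)_+\big)$ for all $i\le w$. Then
\[2R(v,w)\le\ve+\max_{v\le u\le w}\big(\mu(u-v-a)-g(u)+g(v)\big)_+ .\]
\end{enumerate}
\end{thm}

Part (i) is Kaufman's argument \cite{Kau}, in the effective form introduced in \cite{LS18}. For part (ii) we apply Theorem \ref{thm:RW} on the intervals of a partition.

\subsection{Projection bounds on a single interval}
We first restate Theorem \ref{thm:RW} in terms of complexity. Conversions of this kind also appear in \cite{CS}.

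\begin{lem}\label{lem:interval}
Let $0\le u<u'\le w$, $h=u'-u$, $\beta\in[0,1]$ and $\gamma\in(0,1]$. Suppose that $g(u+i)-g(u)\ge\beta i$ and $\phi(i)\ge\gamma i$ for all $i\in[0,h]$. Then
\[2R(u,u')\le(1-\beta-\gamma)_+\,h .\]
\end{lem}
\begin{proof}
By continuity we may assume that $\beta$ and $\gamma$ are rational. Let $n=\lfloor u'r\rfloor-\lfloor ur\rfloor$ and $\delta=2^{-n}$. Rescale the dyadic square with corner $x_u$ to $[0,1)^2$, and let $p$ be the $\delta$-square corresponding to $x_{u'}$. After exchanging the coordinates if necessary, the slope of $\ell$ lies in $[-1,1]$.

Choose a dyadic $\delta$-tube $T$ which meets $p$ and whose slope is within $\delta$ of that of $\ell$. Since $\ord\dist(x,\ell)\ge u'$, the pair $(\ell,x_u)$ determines $T$. It therefore suffices to prove
\begin{equation}\label{eq:RWgoal}
I(p:T\mid x_u)\ge\min\{1,(1+\beta+\gamma)/2\}\,h .
\end{equation}

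Write $q^{(j)}$ for the dyadic ancestor of side $2^{-j}$ of a $\delta$-square $q$. Fix a small rational $\eta>0$. Apply the hypotheses on a sufficiently fine finite set of values of $i$. For most $r$, this gives, for all $j\le n$,
\begin{equation}\label{eq:anc}
K(p^{(j)}\mid x_u)\ge(1+\beta)j-\eta r,\qquad K(T^{(j)}\mid p,x_u)\ge\gamma j-\eta r .
\end{equation}

We use the following \textit{thinning procedure}, with parameters $M$ and $\kappa$, on an enumerated list of distinct $\delta$-squares. Call a dyadic square of side $2^{-j}$, where $0\le j\le n$, \textit{full} once it contains $\lceil2^{-\kappa j}M\rceil$ accepted squares. A square of the list is accepted if none of its ancestors is full when it appears.

Suppose that the list is enumerated from $Y$ by a program of length $O(\log r)$. Suppose also that it contains a square $q$ with
\[M=2^{K(q\mid Y)},\qquad K(q^{(j)}\mid Y)\ge\kappa j-\eta r\quad(j\le n).\]
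We claim that, for large $r$, the number $N$ of accepted squares is at least $2^{-2\eta r}M$. If $q$ is accepted, then $\log M\le\log N+O(\log r)$. Otherwise some $q^{(j)}$ becomes full. The full squares of side $2^{-j}$ can be enumerated, and there are at most $2^{\kappa j}N/M$ of them. Hence
\[\kappa j-\eta r\le\kappa j+\log(N/M)+O(\log r).\]
The claim follows in both cases.

The hypothesis on $q$ with $j=n$ gives $M\ge2^{\kappa n-\eta r}$. Thus $\lceil2^{-\kappa j}M\rceil\le2^{1+\eta r}2^{-\kappa j}M$ for all $j\le n$. So, for large $r$, any collection of at least $2^{-2\eta r}M$ accepted squares is a $(\delta,\kappa,\delta^{-4\eta/h})$-set. This last statement holds for every list that is thinned with the same $M$ and $\kappa$.

Let $\mathcal T$ be the family of dyadic $\delta$-tubes $T'$ with $K(T'\mid x_u)\le K(T\mid x_u)$, and let $M=2^{K(T\mid p,x_u)}$. For each $\delta$-square $p'\subseteq[0,1)^2$, thin the list of tubes of $\mathcal T$ which meet $p'$, with parameters $M$ and $\gamma$. Call $p'$ \textit{rich} if at least $2^{-2\eta r}M$ tubes are accepted. By \eqref{eq:anc} and the claim, $p$ is rich.

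The rich squares can be enumerated from $x_u$ by a program of length $O(\log r)$. Thin them with parameters $2^{K(p\mid x_u)}$ and $1+\beta$. By \eqref{eq:anc} and the claim again, the result is a $(\delta,1+\beta,\delta^{-4\eta/h})$-set $\mathcal P$. For each $p'\in\mathcal P$, keep exactly $\lceil2^{-2\eta r}M\rceil$ of its accepted tubes.

Given $\ve>0$, Theorem \ref{thm:RW} applies once $\eta$ is small enough. It gives
\[2^{K(T\mid x_u)+1}\ge|\mathcal T|\ge\delta^{-\min\{1,(1+\beta+\gamma)/2\}+\ve}\;2^{K(T\mid p,x_u)-2\eta r}.\]
Take logarithms, divide by $r$ and pass to the limit. Letting $\eta$ and then $\ve$ tend to zero proves \eqref{eq:RWgoal}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:proj}}
\begin{proof}[Proof of (i)]
Let $\rho(r)$ be the least power of two which is at least $2^{-wr}$ and at least $\dist(x_w,\ell)$. Then $\ord\rho=w$. Consider the dyadic points $x'$ of precision $\lfloor wr\rfloor$ with $x'_v=x_v$ and $\dist(x',\ell)\le\rho$. Impose the bound $K(x'\mid x'_u)\le K(x_w\mid x_u)$ at all precisions $u\le w$. The resulting set contains $x_w$, and it can be enumerated from $(x_v,\ell)$ with $o(r)$ further bits. By Lemma \ref{lem:select}, it contains a variable $x'$ with
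\[H(x'\mid x_w,\ell)\ge H(x_w\mid x_v,\ell).\]

Let $u=\min\{w,\ord\|x'-x_w\|\}$, so that $v\le u\le w$. Then $x_w$ determines $x'_u$. Both points are within $\rho$ of $\ell$, so together they determine $\omega_{w-u}$. Therefore
\begin{align*}
G(w)-G(u)\ge H(x'\mid x_w)&=H(\omega_{w-u}\mid x_w)+H(x'\mid x_w,\omega_{w-u})\\
&\ge\phi(w-u)+H(x_w\mid x_v,\ell).
\end{align*}
It follows that $I(x_w:\ell\mid x_v)\ge G(u)-G(v)+\phi(w-u)$, which is (i).
\end{proof}

\begin{proof}[Proof of (ii)]
Let $\hat g$ be the greatest convex minorant of $g$ on $[v,w]$. It is $1$-Lipschitz, and it is nondecreasing because $g\ge g(v)$. The closed set $C=\{\hat g=g\}$ contains $v$ and $w$, and $\hat g$ is affine on each gap of $C$.

Let $u_0=v$. Given $u_j<w$, let $u_{j+1}$ be the largest point of $C$ in $(u_j,u_j+a]$ if there is one, and otherwise the first point of $C$ after $u_j$. Since $u_{j+2}>u_j+a$ whenever $u_{j+2}$ is defined, the sequence reaches $w$ in finitely many steps. Put $h_j=u_{j+1}-u_j$.

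If $h_j\le a$, then Lemma \ref{lem:interval} with $\beta=0$ and $\gamma=1-\ve$ gives $2R(u_j,u_{j+1})\le\ve h_j$. If $h_j>a$, then $\hat g$ is affine on $[u_j,u_{j+1}]$, with slope $\beta_j\in[0,1]$. Since $i-\mu(i-a)_+$ is concave in $i$, the lemma applies with $\beta=\beta_j$ and $\gamma=(1-\ve)(1-\mu(h_j-a)/h_j)$. It gives
\[2R(u_j,u_{j+1})\le\ve h_j+\big(\mu h_j-\beta_jh_j-\mu a\big)_+ .\]

If none of these positive parts is nonzero, we are done. Otherwise let $u$ be the right endpoint of the last interval with a nonzero positive part. On that interval $\beta_j<\mu$, so by convexity $\mu i-\hat g(i)$ is nondecreasing for $i\in[v,u]$. Each nonzero positive part is the increment of this function over its interval, less $\mu a$. Their sum is therefore at most $\mu(u-v)-g(u)+g(v)-\mu a$.
\end{proof}

\section{Complexity of distances}\label{sec:dist}
Fix $x,y\in\R^2$ with $d=\|x-y\|\ge10$. For a dyadic point $z$ in the unit dyadic square containing $y$, let $\theta(z)$ be the argument of $z-x_1$. We use a fixed continuous branch, and compute the value to within $2^{-r}$ by a fixed algorithm. Let $G$ and $g$ be as in Section \ref{sec:proj}, and put
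\[F(a)=H(y_a),\qquad f(a)=F(a)-a .\]
Throughout this section we assume that, for all $a\in[0,1]$,
\begin{equation}\label{eq:indep}
H(y_a\mid x)=F(a),\qquad H(\theta(y_1)_a\mid x)=a .
\end{equation}

For $0\le a\le b\le 1$ we define
\begin{align*}
\Lambda(b)&=b-H(d_b\mid x),\\
\Phi(a,b)&=H(y_b\mid x,d_b,y_a),\\
\alpha(b)&=\min\{a\le b\mid\Phi(a,b)=0\}.
\end{align*}
Thus $\Lambda(b)$ is the \textit{loss} in the distance at precision $b$. The number $\alpha(b)$ is the precision to which $y$ must be known before $x$ and $d_b$ determine $y_b$. We call $a\in(0,b)$ a \textit{branching scale} for $b$ if $\Phi(c,b)<\Phi(a,b)$ for all $c\in(a,b]$.

\begin{thm}\label{thm:dist}
Let $0<b\le1$ with $\alpha(b)>0$. Let $a$ be either $\alpha(b)$ or a branching scale for $b$. Put $w=b-a$, and let $0\le v\le w$.
\begin{enumerate}
\item[\textup{(D1)}] We have
\[\Lambda(b)-\Lambda(a+v)\le\max_{v\le u\le w}\big\{g(v)-g(u)+\mu(w-u-a)_+\big\}.\]
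\item[\textup{(D2)}] If $g\ge g(v)$ on $[v,w]$, then
\[2\big(\Lambda(b)-\Lambda(a+v)\big)\le\max_{v\le u\le w}\big(\mu(u-v-a)-g(u)+g(v)\big)_+ .\]
\item[\textup{(D3)}] If $a=\alpha(b)$, then
\[\Lambda(b)-\Lambda(w)\le g(w)-\min_{[w,b]}g+a-\Phi(0,b).\]
\end{enumerate}
\end{thm}

The first two estimates come from pairs of points about $2^{-ar}$ apart, and involve $g$ below $w$. The third comes from pairs chosen with no restriction on their separation, and involves $g$ above $w$. We begin with some elementary properties.

\begin{lem}\label{lem:basic}
Let $0\le a\le c\le b\le1$.
\begin{enumerate}
\item[\textup{(i)}] $H(d_b\mid x,y_a)=F(b)-F(a)-\Phi(a,b)$. In particular, $\Phi(0,b)=f(b)+\Lambda(b)$.
\item[\textup{(ii)}] $0\le\Phi(a,b)-\Phi(c,b)\le c-a$. In particular, $\alpha(b)$ is well defined and $\Phi(0,b)\le\alpha(b)$. If $\alpha(b)>0$, then $\alpha(b)$ is a limit from below of branching scales.
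\item[\textup{(iii)}] $\Lambda(b)-\Lambda(c)=b-c-H(d_b\mid x,d_c)$. In particular, $\Lambda$ is nondecreasing and $1$-Lipschitz.
\item[\textup{(iv)}] If $c\ge\alpha(b)$, then $\Lambda(b)-\Lambda(c)\le f(c)-f(b)$ and $\alpha(c)\ge\alpha(b)$.
\end{enumerate}
\end{lem}
\begin{proof}
The pair $(x,y_b)$ determines $d_b$, so (i) and (iii) follow from the chain rule and \eqref{eq:indep}.

The difference in (ii) equals $H(y_c\mid x,d_b,y_a)$. Given $x$ and $d_b$, the point $y_c$ is determined by its angle to precision $c$, and $y_a$ supplies this angle to precision $a$. This proves the inequality. For small $\eta>0$, the largest $a$ with $\Phi(a,b)=\eta$ is a branching scale, and it tends to $\alpha(b)$ as $\eta\to0$.

In (iv) we have $\Phi(c,b)=0$. By (i), $H(d_b\mid x,d_c)\ge H(d_b\mid x,y_c)=F(b)-F(c)$, which gives the first claim. For $a<\alpha(b)$ we have $0<\Phi(a,b)=H(y_c\mid x,d_b,y_a)\le\Phi(a,c)$, which gives the second.
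\end{proof}

\subsection{Points on a common circle}
\begin{lem}\label{lem:twins}
Let $0\le a\le b\le1$ and $N\in\N$. There are variables $z^1,\dots,z^N$, whose values are dyadic points of precision $\lfloor br\rfloor$, such that each $z=z^n$ has the following properties.
\begin{enumerate}
\item[\textup{(T1)}] $z_a=y_a$ and $\|x-z\|=d+O(2^{-br})$.
\item[\textup{(T2)}] $H(z\mid y_a)\le F(b)-F(a)$, and $H(z\mid x,d_b,z_c)\le\Phi(c,b)$ for all $c\in[a,b]$.
\item[\textup{(T3)}] $H(z\mid x,d_b,y_a,z^1,\dots,z^{n-1})\ge\Phi(a,b)$.
\item[\textup{(T4)}] $H(\theta(z)_c\mid x)=c$ for all $c\le b$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $P(r)$ consist of the dyadic points $z$ of precision $\lfloor br\rfloor$ with $z_a=y_a$ and $\big|\|x_1-z\|-d_b\big|\le4\cdot2^{-\lfloor br\rfloor}$ which satisfy
\begin{align*}
K(z\mid y_a)&\le K(y_b\mid y_a),\\
K(z\mid x_1,\theta(z)_b)&\le K(y_b\mid x_1,\theta(y_b)_b),\\
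K(z\mid x_1,d_b,z_c)&\le K(y_b\mid x_1,d_b,y_c).
\end{align*}
The last bound is imposed at all precisions $c\in[a,b]$. The set $P(r)$ contains $y_b$, and it can be enumerated from $(x_1,d_b,y_a)$ with $o(r)$ further bits. Applying Lemma \ref{lem:select} $N$ times gives (T1)--(T3).

The pair $(x,z)$ determines $(d_b,y_a)$. Hence, by (T3),
\[H(z\mid x)\ge H(d_b,y_a\mid x)+\Phi(a,b)=F(b).\]
By \eqref{eq:indep} and the definition of $P(r)$, we have $H(z\mid x,\theta(z)_b)\le F(b)-b$. So $H(\theta(z)_b\mid x)\ge b$. Since $H(\theta(z)_b\mid\theta(z)_c)\le b-c$, (T4) follows.
\end{proof}

By an \textit{$(a,b)$-pair} we mean a pair $(z,z')=(z^m,z^n)$ with $m<n$, taken from such a family. The next lemma is the key estimate.

\begin{lem}\label{lem:transfer}
For every $(a,b)$-pair $(z,z')$ and every $0\le v\le b-a$,
\[I(x:z,z'\mid x_v)\le H(d_b\mid x,d_{a+v}).\]
\end{lem}
\begin{proof}
Write $D(c)=H(d_c\mid x,y_a)$. By (T3) and Lemma \ref{lem:basic}(i),
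\begin{equation}\label{eq:fine}
H(z,z'\mid x)\ge F(a)+D(b)+2\Phi(a,b)=2F(b)-F(a)-D(b).
\end{equation}

To bound $H(z,z'\mid x_v)$ from above, let $q$ be the number $\|x_v-z\|-\|x_v-y_a\|$, rounded to precision $a+v$. By Observation \ref{obs:geom}(3), replacing $x_v$ with $x$ changes this number by $O(2^{-(a+v)r})$. The same is true with $z'$ in place of $z$. By (T1), it follows that
\[\|x_v-z\|-\|x_v-y_a\|,\qquad \|x_v-z'\|-\|x_v-y_a\|,\qquad d-\|x-y_a\|\]
all agree up to $O(2^{-(a+v)r})$.

Thus $q$ is determined by $(x_v,y_a,z)$, and also by $(x_v,y_a,z')$. Moreover, given $(x,y_a)$, the variables $q$ and $d_{a+v}$ determine each other. Therefore
\begin{align*}
H(z'\mid x_v,y_a,z)&\le H(z'\mid x_v,y_a,q)\\
&=H(z'\mid x_v,y_a)-H(q\mid x_v,y_a)\\
&\le F(b)-F(a)-D(a+v).
\end{align*}
In the last step we used (T2) and $H(q\mid x_v,y_a)\ge H(q\mid x,y_a)$. Since $H(y_a,z)\le F(b)$ by (T2), we obtain
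\[H(z,z'\mid x_v)\le2F(b)-F(a)-D(a+v).\]
Subtracting \eqref{eq:fine} gives
\[I(x:z,z'\mid x_v)\le D(b)-D(a+v)=H(d_b\mid x,y_a,d_{a+v})\le H(d_b\mid x,d_{a+v}).\qedhere\]
\end{proof}

\subsection{The direction of a bisector}
For an $(a,b)$-pair $(z,z')$, put
\[a_0=\ord\|z-z'\|,\qquad \Theta=\theta(z)+\theta(z'),\qquad\chi(i)=H(\Theta_i\mid x).\]
The function $\chi$ is nondecreasing and $1$-Lipschitz.

\begin{lem}\label{lem:bisector}
Let $(z,z')$ be an $(a,b)$-pair with $\Phi(a,b)>0$.
\begin{enumerate}
\item[\textup{(i)}] $a\le a_0<\alpha(b)$. If $a$ is a branching scale for $b$, then $a_0=a$.
\item[\textup{(ii)}] The perpendicular bisector $\ell$ of $z$ and $z'$ satisfies $\ord\dist(x,\ell)\ge b-a_0$. Its function $\phi$, as defined in Section \ref{sec:proj}, equals $\chi$ on $[0,b-a_0]$.
\item[\textup{(iii)}] $\chi(i)=i$ for $i\le a_0$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $c=\min\{a_0,b\}$. By (T1), $c\ge a$. Since $z$ determines $z'_c$, (T3) and (T2) give
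\[\Phi(a,b)\le H(z'\mid x,d_b,z)\le H(z'\mid x,d_b,z'_c)\le\Phi(c,b).\]
This proves (i). Part (ii) follows from (T1) and Observation \ref{obs:geom}(1),(2). Part (iii) follows from (T4), because $\ord|\Theta-2\theta(z)|\ge a_0$.
\end{proof}

Beyond precision $a_0$, the digits of $\theta(z)$ and $\theta(z')$ may cancel in $\Theta$. Theorem \ref{thm:KT} limits this cancellation at any one precision. Ramsey's theorem lets us find a pair for which the limit holds at all precisions together.

\begin{lem}\label{lem:direction}
Let $a$ be a branching scale for $b$, and let $0<\ve<1/2$. There is an $(a,b)$-pair such that, for all $i\le b$,
\[\chi(i)\ge(1-\ve)\big(i-\mu(i-a)_+\big).\]
\end{lem}
\begin{proof}
Let $\lambda'=\lambda-\ve a/4$, and let $m$ be given by Theorem \ref{thm:KT}. Fix a finite set $\Gamma\subseteq(a,b]$ which comes within $\ve a/2$ of every point of $(a,b]$. Choose $N$ so that every coloring of the pairs from an $N$-element set with $|\Gamma|$ colors has a monochromatic $m$-element subset. Take $z^1,\dots,z^N$ from Lemma \ref{lem:twins}, and suppose that the conclusion fails for every pair.

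By Lemma \ref{lem:bisector}, each pair has $a_0=a$, and can fail only at some $i>a$. At such an $i$ we have $\chi(i)<a+\lambda(i-a)-\ve a$. The function $\chi(i)-\lambda i$ is $1$-Lipschitz, so there is an $i\in\Gamma$ with
\[\chi(i)\le a+\lambda(i-a)-\ve a/2\le a+(\lambda-\ve a/2)(i-a).\]
Color the pair by this $i$. After relabeling, we may assume that all pairs from $z^1,\dots,z^m$ have the same color $i$.

Let $Y=(x_1,\theta(y_b)_a)$, and let $X^n$ be the integer $2^{\lfloor ir\rfloor}\theta(z^n)_i$. By (T1) and $a<b$, the angles of any two of our points differ by a quantity of order exactly $a$. Since $a<i$, the integers $X^1,\dots,X^m$ are distinct for most $r$.

For each pair, $\Theta_a$ and $\theta(y_b)_a$ determine each other. Hence, for $n\ne n'$,
\[H(X^n+X^{n'}\mid Y)=\chi(i)-a\le(\lambda-\ve a/2)(i-a).\]
By Lemma \ref{lem:sums}, $H(X^n\mid Y)<i-a$ for some $n$. But (T4) gives $H(X^n\mid Y)=i-a$ for every $n$, a contradiction.
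\end{proof}

\subsection{Proof of Theorem \ref{thm:dist}}
\begin{proof}[Proof of (D1) and (D2)]
Let $a'\le a$ be a branching scale for $b$. Take the $(a',b)$-pair given by Lemma \ref{lem:direction}, and let $\ell$ be its bisector. By Lemma \ref{lem:bisector}, $\ord\dist(x,\ell)\ge b-a'\ge w$ and
\[\phi(i)\ge(1-\ve)\big(i-\mu(i-a')_+\big)\qquad(i\le w).\]
The pair determines $\ell$, so Lemma \ref{lem:transfer} gives $H(d_b\mid x,d_{a'+v})\ge I(x_w:\ell\mid x_v)$. By Lemma \ref{lem:basic}(iii),
\[\Lambda(b)-\Lambda(a'+v)\le(a-a')+R(v,w).\]
Bound $R(v,w)$ by the two parts of Theorem \ref{thm:proj}, and let $\ve\to0$. If $a$ is a branching scale, take $a'=a$. If $a=\alpha(b)$, let $a'$ increase to $a$, using Lemma \ref{lem:basic}(ii). This gives (D1) and (D2).
\end{proof}

\begin{proof}[Proof of (D3)]
Let $\psi=\Phi(0,b)$, which is positive because $\alpha(b)>0$. Let $(z,z')$ be any $(0,b)$-pair, with bisector $\ell$. By Lemma \ref{lem:bisector}, $a_0<a$.

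The tuple $(x,d_b,z,\Theta_a)$ determines $\theta(z')_a$, and hence $z'_a$. By (T2) and $\Phi(a,b)=0$, it then determines $z'$. Also $(x,z)$ determines $\Theta_{a_0}$. So Lemma \ref{lem:bisector}(iii) and (T3) give
\[\chi(a)\ge a_0+H(\Theta_a\mid x,d_b,z)\ge a_0+H(z'\mid x,d_b,z)\ge a_0+\psi .\]
Since $\chi$ is $1$-Lipschitz, $i-\chi(i)\le a-a_0-\psi$ for all $i\le a$.

Apply Theorem \ref{thm:proj}(i) to $\ell$ on the interval $[w,b-a_0]$, whose length is $a-a_0$. This gives
\[I(x_{b-a_0}:\ell\mid x_w)\ge\psi-g(w)+\min_{[w,b]}g .\]
By Lemma \ref{lem:transfer} for a $(0,b)$-pair, with $v=w$, the left side is at most $H(d_b\mid x,d_w)$. Lemma \ref{lem:basic}(iii) now gives (D3).
\end{proof}

\section{Effective dimension of distances}\label{sec:eff}
We can now prove the pointwise form of Theorem \ref{thm:general}.

\begin{thm}\label{thm:eff}
Let $1\le s\le3/2$ and $1\le t\le t_0(s)$. Suppose that distinct points $x,y\in\R^2$ and oracles $A,B\subseteq\N$ satisfy the following as $r\to\infty$.
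\begin{enumerate}
\item[\textup{(C1)}] $\dim^A(x)\ge t$.
\item[\textup{(C2)}] $\dim^A(y)\ge s$.
\item[\textup{(C3)}] $K^{A,x}_r(\pi_x(y))\ge r-o(r)$.
\item[\textup{(C4)}] $K_r^{A,B,x}(y)\ge K^A_r(y)-o(r)$.
\end{enumerate}
Then $\dim^{A,B,x}(\|x-y\|)\ge1-k(s,t)$.
\end{thm}

Multiplying $x$ and $y$ by a power of two, we may assume that $d=\|x-y\|\ge10$. Choose $\mathcal U$ so that $K_r^{A,B,x}(d)/r$ tends to $\dim^{A,B,x}(d)$ along $\mathcal U$. We use the notation of Section \ref{sec:dist}, relative to $A$. Conditions (C3) and (C4) give \eqref{eq:indep}. With $\sigma=s-1$ and $\tau=t-1$, conditions (C1) and (C2) give
\begin{equation}\label{eq:frost}
f(u)\ge\sigma u,\qquad g(u)\ge\tau u\qquad(0\le u\le1).
\end{equation}
We also have
\[K_r^{A,B,x}(y)\le K_r^{A,B,x}(d)+K^A(y_1\mid x_1,d_1)+O(\log r).\]
By (C4), this implies $F(1)\le\dim^{A,B,x}(d)+\Phi(0,1)$. By Lemma \ref{lem:basic}(i), we conclude that $\dim^{A,B,x}(d)\ge1-\Lambda(1)$. It therefore suffices to prove
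\begin{equation}\label{eq:goal}
\Lambda(1)\le k(s,t).
\end{equation}

The plan is to choose a precision at which the loss is worst, and to divide the loss into a late part and an early part. Estimates (D1)--(D3) bound the late part, and a second application of (D2), at a lower precision, bounds the early part. The unknown function $g$ cancels when the two bounds are added.

Call $b\in(0,1]$ \textit{tight} if $\Lambda(c)<\Lambda(b)$ for all $c<b$.

\begin{lem}\label{lem:tight}
Let $b$ be tight, and put $a=\alpha(b)$ and $w=b-a$. Then $0<a<b/2$, and the following hold.
\begin{enumerate}
\item[\textup{(i)}] $g\ge g(w)$ on $[w-a,w]$.
\item[\textup{(ii)}] $2\big(\Lambda(b)-\Lambda(a)\big)\le\mu(w-a)-g(w)$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $a\ge\Phi(0,b)=f(b)+\Lambda(b)>0$. Suppose that $a\ge b/2$. Then there is an $a'\in[b/2,b)$ which either equals $a$ or is a branching scale. Since $g\ge0$, (D2) applies to $a'$ with $v=0$, and its right side is zero. This gives $\Lambda(b)\le\Lambda(a')$, contrary to tightness.

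For (i), let $v$ minimize $g$ on $[w-a,w]$. The right side of (D1) is zero, so tightness forces $a+v=b$. That is, $v=w$.

For (ii), let $v$ maximize $\mu u-g(u)$ over $u\in[0,w]$. Then $g(u)-g(v)\ge\mu(u-v)$ on $[v,w]$. So (D2) applies and its right side is zero. Again tightness forces $v=w$. Now apply (D2) with $v=0$. Its left side is positive and its maximum is attained at $u=w$, which gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eff}]
Write $k=k(s,t)$, and put
\[p=k+\sigma,\qquad\kappa=\frac k{1-\sigma},\qquad\gamma=\frac\kappa{1-\kappa}=\frac k{1-p}.\]
The assumptions on $s$ and $t$ give $0\le\sigma\le1/2$, $0\le\tau\le\mu$ and $0\le k<1/4$. The definition of $k$ is equivalent to
\begin{equation}\label{eq:identity}
(2+\mu)\gamma+\tau=\mu-\frac{\mu p}{1-p}.
\end{equation}
In particular, $2\gamma\le\mu$.

Let $V(b)=\kappa(b-f(b))$. This function is nondecreasing, with $V(0)=0$ and $V(1)\le k$. Suppose that \eqref{eq:goal} fails, and let $b$ be the least point of $[0,1]$ at which $\Lambda-V$ is maximal. Then $b>0$, $\Lambda(b)>V(b)$, and
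\begin{equation}\label{eq:minimal}
\Lambda(b)-\Lambda(c)>V(b)-V(c)\ge0\qquad(c<b).
\end{equation}
So $b$ is tight. All the inequalities used below are homogeneous and involve only precisions at most $b$. After dividing all precisions and all function values by $b$, we may therefore assume that $b=1$. Put
\[a=\alpha(1),\qquad w=1-a,\qquad v=1-2a,\qquad L=\Lambda(1)-\Lambda(w).\]
By Lemma \ref{lem:tight}, $0<a<w<1$ and $v>0$. By tightness, $L>0$.

We collect four inequalities. First, by Lemma \ref{lem:basic} and \eqref{eq:frost},
\begin{equation}\label{eq:ap}
a\ge\Phi(0,1)=\Lambda(1)+f(1)>\kappa+(1-\kappa)f(1)\ge p .
\end{equation}
Second, let $a\le c<1$. By \eqref{eq:minimal} and Lemma \ref{lem:basic}(iv),
\[\Lambda(1)-\Lambda(c)>\kappa\big(1-c+f(c)-f(1)\big)\ge\kappa\big(1-c+\Lambda(1)-\Lambda(c)\big),\]
and so
\begin{equation}\label{eq:rate}
\Lambda(1)-\Lambda(c)>\gamma(1-c)\qquad(a\le c<1).
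\end{equation}
Third, $w<1-p$ by \eqref{eq:ap}. Multiplying \eqref{eq:identity} by $w$ gives
\begin{equation}\label{eq:num}
\big((2+\mu)\gamma+\tau\big)w\ge\mu(w-p).
\end{equation}
Fourth, (D3), \eqref{eq:frost} and \eqref{eq:ap} give
\begin{equation}\label{eq:long}
g(w)\ge\tau w+L-(a-p).
\end{equation}

\medskip\noindent\textit{Case 1: $\Lambda(w)=\Lambda(a)$.} Then $L=\Lambda(1)-\Lambda(a)>\gamma w$ by \eqref{eq:rate}. Averaging \eqref{eq:long} and $g(w)\ge\tau w$, with weights $\mu$ and $1-\mu$, gives
\[g(w)\ge\tau w+\mu(L-a+p).\]
Substituting this into Lemma \ref{lem:tight}(ii), we obtain $(2+\mu)L+\tau w\le\mu(w-p)$. Since $L>\gamma w$, this contradicts \eqref{eq:num}.

\medskip\noindent\textit{Case 2: $\Lambda(w)>\Lambda(a)$.} Let $J$ be the maximum of $\mu u-g(u)$ over $u\in[0,v]$, attained at $u=j$. Then $g\ge g(j)$ on $[j,v]$. Recall from Lemma \ref{lem:tight}(i) that $g\ge g(w)$ on $[v,w]$. Since $a+j\le w$, we also have $L\le\Lambda(1)-\Lambda(a+j)$.

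We first bound the late part of the loss, by showing that
\begin{equation}\label{eq:late}
2L\le\mu v-J-\tau w+(a-p).
\end{equation}
Suppose that $g(j)\ge g(w)$. Apply (D1) on $[j,w]$, treating $u\le v$ and $u\ge v$ separately. This gives
\[L\le\max\{\mu(v-j),\,g(j)-g(w)\}\le\mu(v-j)+g(j)-g(w)=\mu v-J-g(w).\]
Combining this with \eqref{eq:long} yields \eqref{eq:late}. Suppose instead that $g(j)<g(w)$. Then $g\ge g(j)$ on all of $[j,w]$, so (D2) applies there. Using $L>0$, \eqref{eq:frost} and $\tau\le\mu$, we find
\[2L\le\max_{j\le u\le w}\{\mu(u-a)-g(u)\}-J\le\mu v-\tau w-J .\]
Since $a>p$, this also gives \eqref{eq:late}.

We next bound the early part. Let $b'$ be the least point with $\Lambda(b')=\Lambda(w)$. Then $b'$ is tight and $a<b'\le w$. Put $a'=\alpha(b')$. By Lemma \ref{lem:basic}(iv), $a'\ge a$, and so $b'-a'\le v$. Lemma \ref{lem:tight}(ii), applied at $b'$, gives
\begin{equation}\label{eq:early}
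2\big(\Lambda(w)-\Lambda(a')\big)\le\mu(b'-a')-g(b'-a')-\mu a'\le J-\mu a' .
\end{equation}

Add \eqref{eq:late} and \eqref{eq:early}, and use \eqref{eq:rate} with $c=a'$. The result is
\[2\gamma(1-a')+\mu a'<\mu v-\tau w+(a-p).\]
Since $2\gamma\le\mu$ and $a'\ge a$, this remains true with $a$ in place of $a'$. As $v=w-a$, we get
\[(2\gamma+\tau)w<\mu(w-2a)+(a-p).\]
On the other hand, \eqref{eq:num} and $\gamma w\le k\le p$ give $(2\gamma+\tau)w\ge\mu(w-2p)$. Hence $2\mu(a-p)<a-p$. This is impossible, because $a>p$ and $\mu\ge1/2$.

Both cases lead to a contradiction, so \eqref{eq:goal} holds.
\end{proof}

\section{Dimension bounds for distance sets}
It remains to find points to which Theorem \ref{thm:eff} applies. As in \cite{Stull}, we combine Orponen's theorem with a coding argument.

\begin{lem}\label{lem:reduction}
Let $1<s<2$ and $t\ge1$, and let $E\subseteq\R^2$ be analytic with $\dimH(E)>s$. There are an oracle $A$ and a set $\mathcal X\subseteq\R^2$ with $\dimH(\mathcal X)\le t$ such that the following holds. For every $x\notin\mathcal X$ and every oracle $B$, some $y\in E\setminus\{x\}$ satisfies \textup{(C1)--(C4)}.
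\end{lem}

Theorems \ref{thm:main} and \ref{thm:general} follow quickly from this lemma.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:general}]
Choose numbers $s_n\in(1,s)$ increasing to $s$. Since $t_0$ is decreasing, $t\le t_0(s_n)$. Let $A_n$ and $\mathcal X_n$ be given by Lemma \ref{lem:reduction} for $s_n$ and $t$. The set $\mathcal X=\bigcup_n\mathcal X_n$ has dimension at most $t$.

Fix $x\notin\mathcal X$, and let $B$ attain the minimum in Theorem \ref{thm:p2s} for the set $\Delta_xE$. For each $n$, Lemma \ref{lem:reduction} and Theorem \ref{thm:eff} give a point $y\in E$ with
\[\dimH(\Delta_xE)\ge\dim^B(\|x-y\|)\ge\dim^{A_n,B,x}(\|x-y\|)\ge1-k(s_n,t).\]
Letting $n\to\infty$ proves Theorem \ref{thm:general}. Theorem \ref{thm:main} is the case $t=1$, since
\[\frac{\mu}{2+3\mu}=\frac{7-2\mathrm e}{45-13\mathrm e}<\frac16 .\qedhere\]
\end{proof}

\subsection{Proof of Lemma \ref{lem:reduction}}
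\begin{proof}
By Frostman's lemma for analytic sets \cite{BP}, there is a probability measure, supported on a compact subset of $E$, which gives mass $O(\rho^s)$ to every ball of radius $\rho$. Restrict it to two disjoint closed squares of positive mass, and normalize, to obtain $\nu_1$ and $\nu_2$. Both measures have finite $s'$-energy for $1<s'<s$.

Let $A$ encode the $\nu_1$- and $\nu_2$-measures of all dyadic squares. Let $\mathcal X$ be the union of $\{x\mid\dim^A(x)<t\}$ and the exceptional sets of Theorem \ref{thm:orponen} for $\nu_1$ and $\nu_2$. By Theorems \ref{thm:p2s} and \ref{thm:orponen}, $\dimH(\mathcal X)\le t$.

Fix $x\notin\mathcal X$ and an oracle $B$. Then (C1) holds. Let $\nu$ be one of $\nu_1,\nu_2$ whose support does not contain $x$. Write $Q_r(y)$ for the dyadic square of side $2^{-r}$ containing $y$. By Kraft's inequality,
\[\nu\big\{y\mid K^{A,B,x}(Q_r(y))<-\log\nu(Q_r(y))-2\log r\big\}\le r^{-2}.\]
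In the other direction, Shannon--Fano coding gives $K^A(Q)\le-\log\nu(Q)+O(\log r)$ for every dyadic square $Q$ of side $2^{-r}$ and positive mass. By the Borel--Cantelli lemma, for $\nu$-almost every $y$, both $K^A_r(y)$ and $K_r^{A,B,x}(y)$ equal $-\log\nu(Q_r(y))+O(\log r)$. This gives (C2) and (C4).

The same argument, applied to arc length, shows that $K_r^{A,x}(\xi)\ge r-O(\log r)$ for almost every $\xi\in\mathcal S^1$. Since $\pi_{x\#}\nu$ is absolutely continuous, (C3) holds for $\nu$-almost every $y$.
\end{proof}

\appendix
\section{Appendix}

\begin{obs}\label{obs:geom}
Let $\|x-y\|\ge10$, and let $z,z'$ be distinct points within distance $2$ of $y$. Let $\ell$ be their perpendicular bisector, and put $\rho=\big|\|x-z\|-\|x-z'\|\big|$. The following hold, with constants depending only on $\|x-y\|$.
\begin{enumerate}
\item[\textup{(1)}] $\dist(x,\ell)=O(\rho/\|z-z'\|)$.
\item[\textup{(2)}] Modulo $\pi$, the angle of $\ell$ is within $O(\rho/\|z-z'\|)$ of the mean of the arguments of $z-x$ and $z'-x$.
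\item[\textup{(3)}] On the disc of radius $2$ about $x$, the function $\xi\mapsto\|\xi-z\|-\|\xi-z'\|$ has Lipschitz constant $O(\|z-z'\|)$.
\end{enumerate}
\end{obs}
\begin{proof}
Item (1) follows from the identity
\[\dist(x,\ell)=\frac{\big|\|x-z\|^2-\|x-z'\|^2\big|}{2\|z-z'\|}.\]

For (2) we may assume that $\rho<\|z-z'\|/2$. Let $z''$ be the point on the ray from $x$ through $z'$ with $\|x-z''\|=\|x-z\|$. The perpendicular bisector of $z$ and $z''$ bisects the angle at $x$, so its angle is exactly the stated mean. Since $\|z''-z'\|=\rho$, the vectors $z-z'$ and $z-z''$ make an angle of size $O(\rho/\|z-z'\|)$.

For (3), the gradient of the function is $\pi_z(\xi)-\pi_{z'}(\xi)$. This has norm $O(\|z-z'\|)$, because $\xi$ is at distance at least $6$ from both points.
\end{proof}

\end{document}
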